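\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\bp}{\noindent{\it Proof. }}
\newcommand{\ep}[1]{\begin{flushright}$\square$\ [#1]\end{flushright}}
\theoremstyle{plain}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Global rigidity of Lyapunov exponents]{Global rigidity of Lyapunov exponents in every dimension}
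\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C15; 37C40; 37D20; 37D25; 37D30}

\begin{abstract}
Let $f$ be a smooth conservative diffeomorphism of $\T^d$ with a dominated splitting into lines, homotopic to an irreducible hyperbolic automorphism $A$. If $f$ is Anosov or derived from $A$, and has the Lyapunov exponents of $A$, then it is smoothly conjugate to $A$. For $d\ge4$ this was known for small perturbations of $A$.

In the Anosov case no invariant volume is needed: the exponents of the measure of maximal entropy suffice. Examples show that irreducibility is necessary.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism $f$ of $\T^d$ is {\bf conservative} if it preserves a smooth volume probability $m$. We write $\lambda_1(f)\ge\dots\ge\lambda_d(f)$ for its Lyapunov exponents, repeated by multiplicity and averaged over $m$. For a conservative $C^2$ Anosov map, {\bf Pesin's formula} reads
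\begin{equation}\label{pesin}
h_m(f)=\sum_{\lambda_i(f)>0}\lambda_i(f).
\end{equation}
Such a map has the topological entropy of its linear part $A$. So a single equation between the exponents of $f$ and those of $A$ makes $m$ the {\bf measure of maximal entropy}. One expects much more when all the exponents agree.

\begin{question}\label{q.main}
When does equality of the Lyapunov exponents force $f$ to be smoothly conjugate to $A$?
\end{question}

On $\T^3$, Saghin and Yang \cite{SY} proved this for partially hyperbolic Anosov maps. Micena, Moore, Rodriguez Hertz and Ures \cite{MMRU} removed the Anosov hypothesis. In higher dimensions, the answers we know of require $f$ to be $C^1$-close to $A$: see \cite{SY} for simple spectrum, Gogolev, Kalinin and Sadovskaya \cite{GKS} for double exponents, and Brown and Shi \cite{BS} for random maps. The global theorems of DeWitt and Gogolev \cite{DG} and Wang \cite{W} assume that $f$ is Anosov and prescribe the derivative at every periodic orbit. We give a global answer, in every dimension, from the $d$ numbers $\lambda_i(f)$.

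A {\bf dominated splitting of index $j$} is a $Df$-invariant splitting $T\T^d=F_j\oplus G_j$, with $\dim F_j=j$, such that for some $N$ we have $\|Df^Nv\|>2\|Df^Nw\|$ for all unit vectors $v\in F_j(x)$, $w\in G_j(x)$. We say that $f$ has a {\bf simple dominated splitting} if it has one of every index. Then $T\T^d$ is the sum of the line bundles $E_j=F_j\cap G_{j-1}$.

\begin{notation}
$A\in GL(d,\Z)$ is a hyperbolic matrix, and $\rho_1\ge\dots\ge\rho_d$ are the moduli of its eigenvalues. We put
$$\lambda_i(A)=\log\rho_i,\qquad \sigma_j=\rho_1\cdots\rho_j,\qquad k=\#\{i:\rho_i>1\}.$$
$A$ is {\bf irreducible} if its characteristic polynomial is irreducible over $\mathbb Q$.
\end{notation}

\begin{definition}\label{def.DA}
$f$ is {\bf derived from $A$} if there are integers $1\le a\le k\le b\le d-1$ such that:
\begin{enumerate}
\item for each $j\in[a,b]$, some $C^1$-path of diffeomorphisms with a dominated splitting of index $j$ joins $A$ to $f$;
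\item $F_a$ is uniformly expanded and $G_b$ is uniformly contracted by $f$.
\end{enumerate}
\end{definition}

Thus $f$ is partially hyperbolic, and its center is a sum of $b-a$ line bundles. For a conservative map with a simple dominated splitting, $E_1$ is always uniformly expanded and $E_d$ uniformly contracted, because $|\det Df^n|$ is bounded away from $0$ and $\infty$. Hence the definition covers all conservative maps in the connected component of $A$ among diffeomorphisms with a simple dominated splitting.

\begin{maintheo}[Global Lyapunov exponents rigidity]
Let $A$ be irreducible, with $\rho_1>\dots>\rho_d$. Let $f$ be a conservative $C^\infty$ diffeomorphism of $\T^d$, homotopic to $A$, with a simple dominated splitting. Assume one of the following:
\begin{enumerate}
\item[(a)] $f$ is Anosov;
\item[(b)] $f$ is derived from $A$;
\item[(c)] $d=3$.
\end{enumerate}
Then $f$ is $C^\infty$ conjugate to $A$ if and only if
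\begin{equation}\label{equal}
\lambda_i(f)=\lambda_i(A),\qquad i=1,\dots,d.
\end{equation}
If $f$ is only $C^2$, then \eqref{equal} gives a conjugacy of class $C^{1+\text{\rm H\"older}}$.
\end{maintheo}

Case (c) is the Main Theorem of \cite{MMRU}, since in dimension three the hypotheses on $A$ are automatic. We give it a new proof, which does not use accessibility.

\subsection*{Organization of the paper}
The Main Theorem is deduced in Section \ref{s.main} from two results stated in Section \ref{s.rigidity}. Theorem \ref{thmA} says that a map derived from $A$ with the right exponents is Anosov. It needs neither irreducibility nor simple spectrum. Theorem \ref{thmB}, proved in Section \ref{s.B}, treats Anosov maps. It needs neither an invariant volume nor a path to $A$. Section \ref{s.C} shows that the Main Theorem fails for every reducible $A$.

We do not know whether the alternative (a)--(c) can be dropped (Question \ref{q.open}). Nor do we obtain a smooth conjugacy when two eigenvalues have the same modulus, a case that \cite{GKS} covers near $A$ under conditions on the eigenvalues.

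Several ideas come from earlier work. Closed forms were used to bound exponents by Saghin and Xia \cite{SX} and by Costa and Tahzibi \cite{CT}. The inequalities in Theorem \ref{thmA} extend theirs and those of \cite{MT,BKRH} on $\T^3$; our concern is the case of equality. Without domination such inequalities fail \cite{CS}. Propagating a geometric property along a path is the method of Fisher, Potrie and Sambarino \cite{FPS}. Proposition \ref{p.bounded} is close to the Jacobian rigidity results of Buzzi, Shi, Yang and Yang \cite{BSYY}, for one-dimensional foliations, and of Humbert \cite{H}, for Anosov maps.

Theorem \ref{thmB} follows the induction of Gogolev \cite{G}, which starts at the weakest direction. Near $A$, that induction relies on the conjugacy preserving the weak foliations. Far from $A$ we do not know in advance that these foliations exist. Claims \ref{c.translate} and \ref{c.line} replace this input by an average over translations.

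\section{Preliminaries}\label{s.prelim}

All diffeomorphisms are $C^2$, except those along the paths of Definition \ref{def.DA}. We use the flat metric, and $\Leb$ is the Haar probability. Maps and their lifts to $\R^d$ have the same name. The constants $C,c>0$ do not depend on points or on $n$, and $u\asymp v$ means $cv\le u\le Cv$.

A dominated splitting of a given index is unique. It depends continuously on the map in the $C^1$ topology, and it is H\"older when the map is $C^2$. A continuous field of $j$-planes transverse to $G_j$ converges uniformly to $F_j$ under forward iteration. See \cite[Appendix B]{BDV} and \cite{HPS}.

\begin{notation}
$J_jf^n(x)=|\det Df^n(x)|_{F_j}|$ and, once $j$ is fixed,
$$g_n=\sigma_j^{-n}J_jf^n .$$
\end{notation}
We have $g_{n+i}=g_n\cdot g_i\circ f^n$ and, for conservative $f$,
\begin{equation}\label{mean}
\int\log g_n\,dm=n\sum_{i\le j}\big(\lambda_i(f)-\lambda_i(A)\big).
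\end{equation}

Suppose that $F_j$ is uniformly expanded. Then it is tangent to an invariant foliation $W^j$ \cite{HPS}, and $W^j_R(x)$ denotes the leafwise ball of radius $R$. Integrals over leaves are taken with respect to leaf volume. We use three standard properties.
\begin{enumerate}
\item {\bf Bounded distortion.} If $\varphi$ is H\"older and $y\in W^j_R(x)$, then $\sum_{i\ge1}|\varphi(f^{-i}x)-\varphi(f^{-i}y)|\le C_R$.
\item {\bf Polynomial growth.} The volume of $W^j_R(x)$ is at most $CR^C$ for $R\ge1$. Indeed, $O(\log R)$ backward iterates bring this ball to unit size.
\item {\bf Absolute continuity} \cite{PS}. Local holonomies of $W^j$ have Jacobians bounded away from $0$ and $\infty$. So, for fixed $R$ and measurable $\varphi\ge0$,
\begin{equation}\label{ac}
\int\varphi\,dm\asymp\int\Big(\int_{W^j_R(x)}\varphi\Big)dm(x).
\end{equation}
\end{enumerate}

\begin{theorem}[Franks \cite{F}, Manning \cite{M}]
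If $f$ is homotopic to $A$, there is a continuous $h:\R^d\to\R^d$ such that $h-\mathrm{id}$ is $\Z^d$-periodic and $h\circ f=A\circ h$. If $f$ is Anosov, then $h$ is a homeomorphism, and it maps unstable leaves onto unstable leaves.
\end{theorem}

\begin{theorem}[Kalinin--Sadovskaya--Wang {\cite[Theorem 1.1]{KSW}}]\label{t.KSW}
If $A$ is irreducible and a $C^\infty$ diffeomorphism is $C^1$ conjugate to $A$, then the conjugacy is a $C^\infty$ diffeomorphism.
\end{theorem}

\section{Preliminary rigidity results}\label{s.rigidity}

\begin{maintheorem}[Extremal DA-diffeomorphisms are Anosov]\label{thmA}
Let $A$ be any hyperbolic automorphism, and let $f$ be conservative and derived from $A$. Then
\begin{equation}\label{major}
\sum_{i\le j}\lambda_i(f)\le\sum_{i\le j}\lambda_i(A)\qquad\text{for }a\le j\le b.
\end{equation}
If all these inequalities are equalities, then $f$ is Anosov.
\end{maintheorem}

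\begin{maintheorem}[Rigidity of the measure of maximal entropy]\label{thmB}
Let $A$ be irreducible, with $\rho_1>\dots>\rho_k$ and corresponding eigenvectors $e_1,\dots,e_k$. Let $f$ be an Anosov diffeomorphism homotopic to $A$ whose unstable bundle has a dominated splitting into lines $E_1\oplus\dots\oplus E_k$. Suppose that its measure of maximal entropy $\mu$ satisfies
$$\lambda_j(f,\mu)\le\lambda_j(A),\qquad j=1,\dots,k.$$
Then these are equalities, and there are H\"older vector fields $X_j$ spanning $E_j$ such that $\partial_{e_j}h^{-1}=X_j\circ h^{-1}$ everywhere.
\end{maintheorem}

\begin{maintheorem}[Irreducibility is necessary]\label{thmC}
If $A$ is reducible and $\rho_1>\dots>\rho_d$, then $A$ is a $C^\infty$ limit of conservative diffeomorphisms that satisfy \eqref{equal} and are not $C^1$ conjugate to $A$.
\end{maintheorem}

\subsection{Strategy to prove Theorem \ref{thmA}}
\begin{enumerate}
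\item Find closed forms that do not vanish on $F_j$ and on $G_j$. They give \eqref{major}.
\item Show that equality for $j=k$ implies $h_*m=\Leb$.
\item Show that equality for $j$ implies $g_n\asymp1$, provided that $F_j$ is uniformly expanded.
\item Use (2) and (3) to pass uniform expansion from $F_j$ to $F_{j+1}$.
\end{enumerate}

\subsection{Closed forms}
Fix $j\in[a,b]$, and let $\R^d=L_j\oplus L'_j$ be the dominated splitting of index $j$ of $A$. Take a constant $j$-form $\omega$ with kernel $L_j'$ and a constant $(d-j)$-form $\omega'$ with kernel $L_j$, such that $\int\omega\wedge\omega'=1$. Replacing $f$ by $f^2$, we may assume that
$$A^*\omega=\sigma_j\omega,\qquad (A^{-1})^*\omega'=\sigma_j\omega',$$
and that $f$ preserves the orientations of those $F_j$ which are orientable.

\begin{lemma}\label{l.forms}
There are smooth forms $\alpha=\omega+d\xi$ and $\beta=\omega'+d\xi'$ on $\T^d$ such that $\alpha|_{F_j}$ and $\beta|_{G_j}$ vanish nowhere.
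\end{lemma}
\bp
Let $f_t$ be the path from $A$ to $f$, and let $I$ be the set of $t$ for which such an $\alpha$ exists for $f_t$. Then $0\in I$, and $I$ is open because $F_j(f_t)$ varies continuously.

Let $t\in\overline I$. Choose $s\in I$ so close to $t$ that $F_j(f_t)$ is everywhere transverse to $G_j(f_s)$, and let $\alpha_s$ be a form for $f_s$. The planes $Df_s^N(F_j(f_t))$ converge uniformly to $F_j(f_s)$. So, for large $N$, the form $(f_s^N)^*\alpha_s$ vanishes nowhere on $F_j(f_t)$. It is continuous and weakly closed, and its class is a nonzero multiple of $[\omega]$. Rescaling and mollifying it shows that $t\in I$. Hence $1\in I$. For $\beta$, use the path $f_t^{-1}$.
\ep{Lemma \ref{l.forms}}

Define
$$\tau_n=\sigma_j^{-2n}\,(f^n)^*\alpha\wedge(f^{-n})^*\beta .$$

\begin{lemma}\label{l.tau}
For large $n$, $\tau_n=p_nm$ is a probability measure, and $p_n\asymp g_{2n}\circ f^{-n}$. Moreover, for all bounded forms $\eta,\eta'$ on $\R^d$ of degrees $j$ and $d-j$,
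\begin{equation}\label{wedge}
\sigma_j^{-2n}\big|(f^n)^*\eta\wedge(f^{-n})^*\eta'\big|\le C\|\eta\|_\infty\|\eta'\|_\infty\,p_n .
\end{equation}
\end{lemma}
\bp
By domination, $\|\Lambda^jDf^n(x)\|\asymp J_jf^n(x)$. Also $(f^n)^*\alpha/J_jf^n$ differs by a uniform $o(1)$ from a form with kernel $G_j$ and norm $\asymp1$. The same holds for $f^{-n}$ and $\beta$, with $F_j$ and $G_j$ exchanged. Since $f$ is conservative, the Jacobian of $f^{-n}$ on $G_j(x)$ is $\asymp J_jf^n(f^{-n}x)$. Finally,
$$J_jf^n(x)\,J_jf^n(f^{-n}x)=J_jf^{2n}(f^{-n}x).$$
This gives $|p_n|\asymp g_{2n}\circ f^{-n}$, and \eqref{wedge} with $|p_n|$. In particular $p_n$ has constant sign. In cohomology, $\int\tau_n=\int\omega\wedge\omega'=1$, so $p_n>0$.
\ep{Lemma \ref{l.tau}}

By Jensen's inequality, $0\ge\int\log p_n\,dm\ge\int\log g_{2n}\,dm-C$. Letting $n\to\infty$ in \eqref{mean} proves \eqref{major}. From now on we assume that equality holds in \eqref{major} for all $j\in[a,b]$.

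\subsection{The image of the volume}

\begin{proposition}\label{p.haar}
$h_*m=\Leb$.
\end{proposition}
\bp
Take $j=k$, so that $L_k$ and $L_k'$ are the unstable and stable spaces of $A$.

\begin{claim}\label{c.fourier}
$h_*\tau_n\to\Leb$ weakly.
\end{claim}
\bp
Let $q\ne0$ be an integer linear form. We must show that $\int e^{2\pi iq\circ h}\,\tau_n\to0$. Write $q=q^u+q^s$, where $q^u$ vanishes on $L_k'$ and $q^s$ vanishes on $L_k$. Then $q^uA^{-n}\to0$ and $q^sA^n\to0$. We have $q^u\neq0$, since the nonzero integer forms $qA^n$ cannot tend to $0$. On $\R^d$, put
$$\phi_n=e^{2\pi i\,q^uA^{-n}},\qquad\phi'_n=e^{2\pi i\,q^sA^{n}},\qquad\Phi_n=(\phi_n\circ f^n)(\phi'_n\circ f^{-n}).$$
Translation by $z\in\Z^d$ multiplies the two factors of $\Phi_n$ by $e^{2\pi iq^u(z)}$ and $e^{2\pi iq^s(z)}$. So $\Phi_n$ is periodic. Since $h=A^{-n}hf^n=A^nhf^{-n}$ and $h-\mathrm{id}$ is bounded, $\Phi_n\to e^{2\pi iq\circ h}$ uniformly. Consider
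\begin{align*}
\alpha_n&=\phi_n\omega+d(\phi_n\xi)=\phi_n\alpha+d\phi_n\wedge\xi,\\
\beta_n&=\phi'_n\omega'+d(\phi'_n\xi')=\phi'_n\beta+d\phi'_n\wedge\xi'.
\end{align*}
The form $\beta_n$ is closed, because $d\phi'_n\wedge\omega'=0$. The form $\omega$ is divisible by the nonzero linear form $q^uA^{-n}$, so $\phi_n\omega=d(\phi_n\zeta_n)$ for some constant form $\zeta_n$. Therefore
$$(f^n)^*\alpha_n\wedge(f^{-n})^*\beta_n=d\Big[(f^n)^*\big(\phi_n(\zeta_n+\xi)\big)\wedge(f^{-n})^*\beta_n\Big].$$
The bracket is $\Phi_n$ times a periodic form, so the left side has integral zero over $\T^d$. Now $d\phi_n$ and $d\phi_n'$ tend to $0$ uniformly. By \eqref{wedge}, $\sigma_k^{-2n}$ times the left side differs from $\Phi_n\tau_n$ by $o(1)\tau_n$. Hence $\int\Phi_n\tau_n\to0$.
\ep{Claim \ref{c.fourier}}

By \eqref{mean} and Lemma \ref{l.tau}, $\int\log p_n\,dm\ge-C$. For continuous $\varphi$, Jensen's inequality gives
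$$\int\varphi\circ h\,dm-C\le\log\int e^{\varphi\circ h}p_n\,dm\longrightarrow\log\int e^\varphi\,d\Leb .$$
Let $Z$ be a compact set with $\Leb(Z)=0$, and let $\varphi$ decrease to $t\mathbf 1_Z$. We get $t\,h_*m(Z)\le C$ for every $t>0$. So $h_*m\ll\Leb$. Since $h_*m$ is $A$-invariant and $\Leb$ is ergodic, they coincide.
\ep{Proposition \ref{p.haar}}

\subsection{Jacobians along an expanding foliation}

\begin{lemma}\label{l.growth}
If $j\in[a,b]$ and $F_j$ is uniformly expanded, then there is $R$ such that
\begin{equation}\label{growth}
\int_{W^j_R(x)}g_n\asymp1\qquad\text{for all }x\in\T^d,\ n\ge0.
\end{equation}
\end{lemma}
\bp
Orient $F_j$ by $\alpha$, so that $c_1\le\alpha\le C_1$ on positive unit $j$-vectors of $F_j$. As $f-A$ is periodic and $C^2$, we have $f^*\alpha=\sigma_j\alpha+d\gamma$ with $\gamma$ of class $C^1$. Hence
$$\sigma_j^{-n}(f^n)^*\alpha-\alpha=\sum_{i<n}\sigma_j^{-i-1}\,d\big((f^i)^*\gamma\big).$$
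For an invertible $j\times j$ matrix $B$, $\|\Lambda^{j-1}B\|=|\det B|\,\|B^{-1}\|$. So the restriction of $(f^i)^*\gamma$ to $F_j$ has norm at most $C\kappa^iJ_jf^i$, for some $\kappa<1$.

On $W^j(x)$ let $\chi=e^{-\eps r}$, where $r$ is the leafwise distance to $x$. Then $|d\chi|\le\eps\chi$ almost everywhere. Put
$$I_n=\int_{W^j(x)}\chi g_n,\qquad K_n=\sigma_j^{-n}\int_{W^j(x)}\chi\,(f^n)^*\alpha\ \in[c_1I_n,C_1I_n].$$
Polynomial growth makes these integrals finite and justifies integration by parts. We obtain
$$|K_n-K_0|\le C_2\,\eps\max_{i<n}I_i,$$
where $C_2$ does not depend on $\eps$. Fix $\eps=c_1^2/(4C_1C_2)$. If $I_i\le(2C_1/c_1)I_0$ for all $i<n$, then $|K_n-K_0|\le c_1I_0/2$, and so
$$\frac{c_1}{2C_1}I_0\le I_n\le\frac{2C_1}{c_1}I_0 .$$
By induction this holds for all $n$. Since $I_0\asymp1$, we get $I_n\asymp1$, uniformly in $x$.

This gives the upper bound in \eqref{growth} for every fixed radius. Averaging the bound for unit balls over their centers gives
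$$\int_{\{r>R\}}\chi g_n\le C\int_{\{r>R-1\}}\chi .$$
The right side tends to $0$ uniformly as $R\to\infty$. So the lower bound holds for large $R$.
\ep{Lemma \ref{l.growth}}

The next statement does not use Definition \ref{def.DA}.

\begin{proposition}\label{p.bounded}
Let $f$ be conservative, with $F_j$ uniformly expanded. If \eqref{growth} holds and $\int\log g_1\,dm=0$, then $g_n\asymp1$ on $\T^d$.
\end{proposition}
\bp
By \eqref{ac} and \eqref{growth}, $\int g_n\,dm\le C$. Let $w_N=\frac1N\sum_{n<N}g_n$, and let $\mathcal I$ be the $\sigma$-algebra of invariant sets.

\begin{claim}\label{c.w}
$w_N$ converges almost everywhere to a finite function $w>0$, which satisfies $g_n=w/(w\circ f^n)$ and $\mathbb E(1/w\mid\mathcal I)=1$.
\end{claim}
\bp
The functions $v_N=\sqrt{w_N}$ are bounded in $L^2(m)$, and
$$\big\|\sqrt{g_1}\;v_N\circ f-v_N\big\|_2^2\le\|g_1\,w_N\circ f-w_N\|_1=\tfrac1N\|g_N-1\|_1\to0 .$$
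So a weak limit point $v\ge0$ satisfies $\sqrt{g_1}\;v\circ f=v$.

By concavity of the logarithm, $\int\log v_N\,dm\ge0$. For $\eps>0$, the set of $u\ge0$ in $L^2$ with $\int\log(u+\eps)\,dm\ge0$ is closed and convex, so it contains $v$. Letting $\eps\to0$ shows that $v>0$ almost everywhere.

Thus $g_n=v^2/(v^2\circ f^n)$. By Birkhoff's theorem for nonnegative functions, $w_N\to w:=v^2\,\mathbb E(v^{-2}\mid\mathcal I)$, and $w$ is finite by Fatou's lemma. Both identities follow.
\ep{Claim \ref{c.w}}

\begin{claim}\label{c.dist}
For almost every $x$, $\int_{W^j_R(x)}w\asymp w(x)$.
\end{claim}
\bp
Take increasing compact sets $Q_i$, with $m(Q_i)\to1$, on which $w$ is continuous and positive. Let $Y$ be the set of points whose backward orbit satisfies the cocycle identity of Claim \ref{c.w} and visits some $Q_i$ with frequency greater than $1/2$. It has full measure. If $x,y\in Y$ and $y\in W^j_R(x)$, then
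$$\frac{w(y)}{w(x)}=\frac{w(f^{-n}y)}{w(f^{-n}x)}\cdot\frac{g_n(f^{-n}x)}{g_n(f^{-n}y)} .$$
The two orbits are in the same $Q_i$ at infinitely many common times, and along these times the first factor tends to $1$. The second factor is $\asymp1$ by bounded distortion. By \eqref{ac}, $Y$ has full volume in almost every $W^j_R(x)$.
\ep{Claim \ref{c.dist}}

Fatou's lemma on leaves, \eqref{growth} and Claim \ref{c.dist} give $w\le C$ almost everywhere. As $1/w$ is integrable, the $L^1$ ergodic theorem now gives
$$w_N=w\cdot\frac1N\sum_{n<N}\frac1{w\circ f^n}\longrightarrow w\qquad\text{in }L^1(m).$$
By \eqref{ac}, a subsequence converges in $L^1(W^j_R(x))$ for almost every $x$. So the lower bound in \eqref{growth} passes to $w$, and Claim \ref{c.dist} gives $w\ge c$. Therefore $g_n\asymp1$ almost everywhere, and everywhere by continuity.
\ep{Proposition \ref{p.bounded}}

\subsection{The center bundles}

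\begin{lemma}\label{l.step}
If $a\le j<k$ and $F_j$ is uniformly expanded, then so is $F_{j+1}$.
\end{lemma}
\bp
By Lemma \ref{l.growth} and Proposition \ref{p.bounded}, $J_jf^n\le C\sigma_j^n$. We have $G_j=E_{j+1}\oplus G_{j+1}$. Using an adapted metric \cite{Go}, choose a continuous Riemannian norm for which $\|Df|_{G_j(y)}\|=\|Df|_{E_{j+1}(y)}\|$ for every $y$.

Suppose that the line bundle $E_{j+1}$ is not uniformly expanded. By compactness, there is a point $x$ such that
$$\prod_{i<n}\|Df|_{G_j(f^ix)}\|=\|Df^n|_{E_{j+1}(x)}\|\le1\qquad\text{for all }n\ge1 .$$
The plaque family theorem \cite[Theorem 5.5]{HPS} gives a continuous family of $C^1$ discs $P(y)$, tangent to $G_j(y)$ at $y$, such that $f(P_\delta(y))\subset P(fy)$ for small radii $\delta$. Given $\eps>0$, choose $\delta$ so that $f|_{P_\delta(y)}$ has Lipschitz constant at most $e^\eps\|Df|_{G_j(y)}\|$. Let $S_n\subset P(x)$ be the disc of radius $\delta e^{-\eps n}$ centered at $x$. Then $f^i(S_n)\subset P_\delta(f^ix)$ for $0\le i\le n$. Put
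$$U_n=\bigcup_{z\in S_n}f^{-n}\big(W^j_\delta(f^nz)\big).$$
Each set in this union has leaf volume at least $c\,\sigma_j^{-n}$. The disc $S_n$ is transverse to $W^j$ and has volume at least $c\,e^{-\eps dn}$. By absolute continuity,
$$m(U_n)\ge c\,e^{-\eps dn}\sigma_j^{-n}.$$

On the other hand, lift $U_n$ to $\R^d$. Both $U_n$ and $f^n(U_n)$ have bounded diameter, so
$$h(U_n)\subset h(x)+\{v:|v|\le C,\ |A^nv|\le C\}.$$
This set has volume at most $C\sigma_k^{-n}$. Proposition \ref{p.haar} gives $m(U_n)\le C\sigma_k^{-n}$. Since $\sigma_j<\sigma_k$, the two estimates contradict each other for small $\eps$.
\ep{Lemma \ref{l.step}}

Starting from $F_a$, we find that $F_k$ is uniformly expanded. The map $f^{-1}$ is derived from $A^{-1}$, and it satisfies the corresponding equalities because the exponents of $f$, like those of $A$, add up to zero. So $G_k$ is uniformly contracted, and $f$ is Anosov.
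\ep{Theorem \ref{thmA}}

\section{Proof of Theorem \ref{thmB}}\label{s.B}

Each line $\R e_j$ is dense in $\T^d$, because its closure is an $A$-invariant subtorus. This is our only use of irreducibility. Replacing $f$ by $f^2$, we assume that $Ae_j=\rho_je_j$. Let $L_j$ be the span of $e_1,\dots,e_j$.

The translations of $\T^d$ give a continuous action
$$T_v(x)=h^{-1}(h(x)+v),\qquad f\circ T_v=T_{Av}\circ f .$$
The family $\{T_v\}_{v\in\T^d}$ is equicontinuous. Since $\mu=h^{-1}_*\Leb$, the map $v\mapsto T_vx$ sends $\Leb$ to $\mu$ for every $x$.

\subsection{Strategy}
We argue by descending induction on the statement
\begin{equation}\tag{$H_j$}
h\text{ maps the leaves of }W^j\text{ onto the cosets of }L_j .
\end{equation}
It holds for $j=k$. Assuming $(H_j)$, we show that $h$ sends curves tangent to $E_j$ to straight lines. We then construct $X_j$ and deduce $(H_{j-1})$.

Note that $(H_j)$ makes every $T_v$ preserve $W^j$. Recall also that a path of small diameter contained in a leaf lies in a single plaque.

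\subsection{The weakest direction}
An {\bf $E_j$-arc} is a $C^1$ arc tangent to $E_j$ and contained in a leaf of $W^j$. By Peano's theorem, every point is interior to one. We do not assume uniqueness. Fix an $E_j$-arc $\gamma$ so short that each $T_v\gamma$ lies in a ball on which the direction of $E_j$ is almost constant.

The first claim is related to the invariance of center curves under stable holonomy \cite{BBI}.

\begin{claim}\label{c.translate}
For $\Leb$-almost every $v$, $T_v\gamma$ is an $E_j$-arc of length at most $C$.
\end{claim}
\bp
For $j=1$ there is nothing to prove, so let $j\ge2$. Fix a closed cone field about $E_j$ in $F_j$ which meets $F_{j-1}$ only at $0$. Its backward iterates converge uniformly to $E_j$.

By ergodicity, for almost every $v$ there are arbitrarily large $N$ for which $A^Nv$ is as close to $0$ in $\T^d$ as we wish. Cut $f^N\gamma$ at points $y_i$ into subarcs of length between $\delta$ and $2\delta$, where $\delta$ is small and fixed. Put $y_i'=T_{A^Nv}\,y_i$. For such $N$, the distances $d(y_i,y_i')$ are uniformly much smaller than $\delta$. So the chord from $y'_i$ to $y'_{i+1}$ is almost parallel to the oriented tangent of $f^N\gamma$ at $y_i$.

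These two points lie in one small plaque of $W^j$, which is a graph with small derivative over a $j$-plane. Join them by the graph of a segment. If $\delta$ is small enough, we obtain a piecewise $C^1$ curve $c_N$ in a leaf of $W^j$, tangent to the cone field. At each corner, its two tangents lie in the same half of the cone.

The curve $f^{-N}c_N$ passes through the points $f^{-N}y_i'$ of $T_v\gamma$, in order. Between consecutive points, both curves have diameter $o(1)$, because $f^{-N}$ contracts plaques. So $f^{-N}c_N$ converges to $T_v\gamma$, up to parametrization. Its tangents converge uniformly to $E_j$ and are consistently oriented. As $E_j$ is almost constant near $T_v\gamma$, the lengths of these curves are bounded independently of $v$. By the Arzel\`a--Ascoli theorem, their arclength parametrizations subconverge to an integral curve of $E_j$, whose image is $T_v\gamma$.
\ep{Claim \ref{c.translate}}

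Write $a_n(x)=\|Df^n|_{E_j(x)}\|$.

\begin{claim}\label{c.line}
$h(\gamma)$ is a segment parallel to $e_j$. Moreover, $\lambda_j(f,\mu)=\lambda_j(A)$ and $\int a_n^{-1}d\mu\le C\rho_j^{-n}$.
\end{claim}
\bp
For large $n$, cut $f^n\gamma$ into $M_n\ge c\,\mathrm{length}(f^n\gamma)$ subarcs of length between $\delta$ and $2\delta$. Call their initial points $f^nx_i$. The endpoints of each subarc are at least $\delta/2$ apart. By equicontinuity, their images under any $T_{A^nv}$ are at least $\delta'$ apart, for some uniform $\delta'>0$.

So, for almost every $v$, the $E_j$-arc $f^n(T_v\gamma)$ contains $M_n$ nonoverlapping subarcs of length $\delta'$, starting at the points $f^n(T_vx_i)$. Pull them back by $f^n$. Bounded distortion and Claim \ref{c.translate} give
$$\sum_{i=1}^{M_n}a_n(T_vx_i)^{-1}\le C\,\mathrm{length}(T_v\gamma)\le C .$$
Integrating in $v$, we get $M_n\int a_n^{-1}d\mu\le C$. In $\R^d$ we have $\diam A^nh(\gamma)\le\mathrm{length}(f^n\gamma)+C$. Therefore
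\begin{equation}\label{key}
\big(\diam A^nh(\gamma)-C\big)\int a_n^{-1}d\mu\le C .
\end{equation}
Since $h(\gamma)$ is a nontrivial arc in a coset of $L_j$, we have $\diam A^nh(\gamma)\ge c\rho_j^n$. By Jensen's inequality and the hypothesis,
$$\int a_n^{-1}d\mu\ge e^{-n\lambda_j(f,\mu)}\ge\rho_j^{-n}.$$
With \eqref{key}, these two bounds give $\int a_n^{-1}d\mu\le C\rho_j^{-n}$, $\lambda_j(f,\mu)=\log\rho_j$, and $\diam A^nh(\gamma)\le C\rho_j^n$. The last estimate forces the coordinates along $e_1,\dots,e_{j-1}$ to be constant on $h(\gamma)$.
\ep{Claim \ref{c.line}}

Hence the orbits of the flow $T_{te_j}$ are $C^1$ curves tangent to $E_j$. This flow orients $E_j$ continuously, and $f$ preserves the orientation.

\begin{claim}\label{c.field}
There is a H\"older vector field $X_j$ spanning $E_j$ such that
$$Df\,X_j=\rho_j\,X_j\circ f\qquad\text{and}\qquad\frac d{dt}T_{te_j}x=X_j(T_{te_j}x).$$
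\end{claim}
\bp
The function $\psi=\log\rho_j-\log a_1$ is H\"older and has $\mu$-integral zero. By the Gibbs property of $\mu$ and Claim \ref{c.line}, its pressure satisfies
$$P(\psi)-h_{top}(f)=\lim_n\frac1n\log\int\rho_j^na_n^{-1}d\mu\le0 .$$
So $\mu$ is an equilibrium state of $\psi$ as well as of $0$. Two H\"older potentials with the same equilibrium state differ by a constant and a H\"older coboundary \cite[Proposition 4.5]{B}. Here the constant is zero. Rescaling the positive unit section of $E_j$, we obtain a H\"older field $X_j$ which satisfies the first identity.

Let $\theta(x,t)$ be the signed length of the orbit segment from $x$ to $T_{te_j}x$, in the norm for which $X_j$ has length one. It is a continuous additive cocycle over the flow, and $\theta(fx,\rho_jt)=\rho_j\theta(x,t)$. The flow is conjugate to a minimal linear flow, so it is uniquely ergodic. Hence $\theta(x,t)/t$ converges uniformly to a constant $\theta_0>0$ as $|t|\to\infty$. It follows that
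$$\theta(x,t)=\lim_n\rho_j^{-n}\theta(f^nx,\rho_j^nt)=\theta_0t .$$
Replacing $X_j$ by $\theta_0X_j$ gives the second identity.
\ep{Claim \ref{c.field}}

The second identity says that $\partial_{e_j}h^{-1}=X_j\circ h^{-1}$. It remains to continue the induction.

\subsection{The next foliation}

\begin{claim}\label{c.next}
If $j\ge2$, then $(H_{j-1})$ holds.
\end{claim}
\bp
By Claim \ref{c.field}, in flat coordinates and uniformly in $x$,
\begin{equation}\label{taylor}
f^{-n}(T_{te_j}x)=T_{t\rho_j^{-n}e_j}(f^{-n}x)=f^{-n}x+t\rho_j^{-n}X_j(f^{-n}x)+o(\rho_j^{-n}).
\end{equation}
We first show that, for $y\in W^j(x)$,
\begin{equation}\label{char}
y\in W^{j-1}(x)\iff d(f^{-n}x,f^{-n}y)=o(\rho_j^{-n}).
\end{equation}
The direct implication follows from $a_n\asymp\rho_j^n$ and domination. For the converse, iterate backward until $y$ is close to $x$ in the leaf. By transversality, $T_{se_j}y\in W^{j-1}(x)$ for some $s$. The direct implication gives $d(f^{-n}y,f^{-n}T_{se_j}y)=o(\rho_j^{-n})$, so $s=0$ by \eqref{taylor}.

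Now let $y\in W^{j-1}(x)$. Subtract the formulas \eqref{taylor} for $x$ and $y$, and use the continuity of $X_j$. By \eqref{char}, $T_{te_j}y\in W^{j-1}(T_{te_j}x)$. So every $T_{te_j}$ preserves $W^{j-1}$. A uniform limit of paths contained in plaques of a foliation box is contained in a plaque. As $\R e_j$ is dense, every $T_v$ preserves $W^{j-1}$.

Thus the foliation $h(W^{j-1})$ is invariant under all translations. Its lifted leaf $S$ through $0\in\R^d$ is a path-connected subgroup, hence a linear subspace \cite{Y}. This subspace is $A$-invariant, has dimension $j-1$, and lies in $L_j$. It does not contain $e_j$, because $E_j$ is transverse to $F_{j-1}$. The eigenvalues of $A$ on $L_j$ are distinct, so $S=L_{j-1}$.
\ep{Claim \ref{c.next} + Theorem \ref{thmB}}

\section{Proof of Theorem \ref{thmC}}\label{s.C}

This is the construction of de la Llave \cite{L}; see also \cite{G}. Let $e_i$ be an eigenvector for the eigenvalue of modulus $\rho_i$. The characteristic polynomial is reducible and has simple roots, so there is a rational invariant subspace $V\ne0$ with $e_1\notin V$. Since $|\det A|_V|=1$, $V$ contains some $e_j$ with $1<\rho_j<\rho_1$. Write $Ae_j=\nu e_j$. Choose an integer linear form $q$ that vanishes on $V$ and has $q(e_1)\neq0$. For small $\eps>0$, put
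$$f(x)=Ax+\eps\cos(2\pi q(x))\,e_j .$$
The derivative $Df$ preserves $V$ and agrees with $A$ on $V$ and on $\R^d/V$. So $f$ preserves $\Leb$ and satisfies \eqref{equal}. Since $q\circ f^n=q\circ A^n$, the conjugacy is $h=\mathrm{id}+u\,e_j$, where
$$u(x)=\eps\sum_{n\ge0}\nu^{-n-1}\cos(2\pi q(A^nx)).$$
The Fourier coefficient of the distribution $\partial_{e_1}u$ at the frequency $qA^n$ has modulus $c(\rho_1/\rho_j)^n$. These coefficients are unbounded, so $h$ is not $C^1$. Any other conjugacy differs from $h$ by an affine map \cite{Wa}.
\ep{Theorem \ref{thmC}}

For irreducible $A$ the following remains open.

\begin{question}\label{q.open}
Let $d\ge4$. Is every conservative diffeomorphism homotopic to $A$, with a simple dominated splitting and satisfying \eqref{equal}, Anosov?
\end{question}

The path in Definition \ref{def.DA} was used only to produce the forms of Lemma \ref{l.forms}. So these forms cannot all exist for a counterexample.

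\section{Proof of the Main Theorem}\label{s.main}

A $C^1$ conjugacy clearly implies \eqref{equal}. Conversely, assume \eqref{equal}.

\begin{claim}\label{c.anosov}
$f$ is Anosov.
\end{claim}
\bp
In case (b), this is Theorem \ref{thmA}.

In case (c), $f$ is partially hyperbolic. By Potrie \cite{P} and Hammerlindl--Potrie \cite[Section 3]{HP}, its lifted strong unstable foliation is quasi-isometric, and the directions of long chords of its leaves converge uniformly to $\R e_1$. Let $h_1$ be the $e_1$-coordinate of $h$. For a sufficiently long strong unstable arc with endpoints $x,y$, the length is therefore $\asymp|h_1(x)-h_1(y)|$. Since $h_1\circ f=\pm\rho_1h_1$, this proves \eqref{growth} for $j=1$.

Proposition \ref{p.bounded} gives $\|Df^n|_{E_1}\|\asymp\rho_1^n$. The same argument for $f^{-1}$ gives $\|Df^n|_{E_3}\|\asymp\rho_3^n$. As $f$ is conservative, $\|Df^n|_{E_2}\|\asymp\rho_2^n$. So $f$ is Anosov.
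\ep{Claim \ref{c.anosov}}

By \eqref{pesin} and \eqref{equal}, $h_m(f)=h_{top}(A)=h_{top}(f)$. So $m$ is the measure of maximal entropy. By uniqueness of dominated splittings, the unstable and stable bundles are $F_k$ and $G_k$. Theorem \ref{thmB}, applied to $f$ and to $f^{-1}$, gives
$$\partial_{e_j}h^{-1}=X_j\circ h^{-1},\qquad j=1,\dots,d.$$
These partial derivatives are continuous and linearly independent. So $h^{-1}$ is a $C^1$ diffeomorphism, and its derivative is H\"older because the $X_j$ are. If $f$ is $C^\infty$, then $h$ is $C^\infty$ by Theorem \ref{t.KSW}.
\ep{Main Theorem}

\begin{remark}
Case (a) holds without an invariant volume, if the exponents in \eqref{equal} are those of the measure of maximal entropy or those of the SRB measure. In the second case, the entropy formula shows that the two measures coincide. The rest of the proof is unchanged.
\end{remark}

\begin{thebibliography}{MMRU}
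\bibitem[BKRH]{BKRH} J. Bochi, A. Katok, F. Rodriguez Hertz, \emph{Flexibility of Lyapunov exponents}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[BDV]{BDV} C. Bonatti, L. D\'iaz, M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.
\bibitem[B]{B} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, 1975.
\bibitem[BBI]{BBI} M. Brin, D. Burago, S. Ivanov, \emph{On partially hyperbolic diffeomorphisms of 3-manifolds with commutative fundamental group}, in Modern dynamical systems and applications, Cambridge Univ. Press, 2004.
\bibitem[BS]{BS} A. Brown, Y. Shi, \emph{Lyapunov spectrum rigidity and simultaneous linearization for random Anosov diffeomorphisms}, arXiv:2601.04679.
\bibitem[BSYY]{BSYY} J. Buzzi, Y. Shi, F. Yang, J. Yang, \emph{Margulis measures on expanding foliations: construction and rigidity}, arXiv:2607.13556.
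\bibitem[CS]{CS} P. Carrasco, R. Saghin, \emph{Extended flexibility of Lyapunov exponents for Anosov diffeomorphisms}, arXiv:2101.07089.
\bibitem[CT]{CT} J. S. Costa, A. Tahzibi, \emph{Rigidity of Lyapunov exponents for derived from Anosov diffeomorphisms}, Ergodic Theory Dynam. Systems.
\bibitem[DG]{DG} J. DeWitt, A. Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, arXiv:2309.07323.
\bibitem[FPS]{FPS} T. Fisher, R. Potrie, M. Sambarino, \emph{Dynamical coherence of partially hyperbolic diffeomorphisms of tori isotopic to Anosov}, Math. Z. 278 (2014).
\bibitem[F]{F} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).
\bibitem[G]{G} A. Gogolev, \emph{Smooth conjugacy of Anosov diffeomorphisms on higher-dimensional tori}, J. Mod. Dyn. 2 (2008).
\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, V. Sadovskaya, \emph{Local rigidity of Lyapunov spectrum for toral automorphisms}, Israel J. Math. 238 (2020).
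\bibitem[Go]{Go} N. Gourmelon, \emph{Adapted metrics for dominated splittings}, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem[HP]{HP} A. Hammerlindl, R. Potrie, \emph{Pointwise partial hyperbolicity in three-dimensional nilmanifolds}, J. Lond. Math. Soc. 89 (2014).
\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, 1977.
\bibitem[H]{H} T. Humbert, \emph{Unstable entropy for Anosov diffeomorphisms on tori isotopic to Anosov linear maps}, arXiv:2610.24647.
\bibitem[KSW]{KSW} B. Kalinin, V. Sadovskaya, Z. J. Wang, \emph{Global smooth rigidity for toral automorphisms}, arXiv:2407.13877.
\bibitem[L]{L} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).
\bibitem[M]{M} A. Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974).
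\bibitem[MMRU]{MMRU} F. Micena, R. Moore, J. Rodriguez Hertz, R. Ures, \emph{Measures of maximal entropy that are SRB}, arXiv:2404.05645.
\bibitem[MT]{MT} F. Micena, A. Tahzibi, \emph{Regularity of foliations and Lyapunov exponents of partially hyperbolic dynamics}, arXiv:1203.0142.
\bibitem[P]{P} R. Potrie, \emph{Partial hyperbolicity and foliations in $\T^3$}, J. Mod. Dyn. 9 (2015).
\bibitem[PS]{PS} C. Pugh, M. Shub, \emph{Ergodicity of Anosov actions}, Invent. Math. 15 (1972).
\bibitem[SX]{SX} R. Saghin, Z. Xia, \emph{Geometric expansion, Lyapunov exponents and foliations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem[SY]{SY} R. Saghin, J. Yang, \emph{Lyapunov exponents and rigidity of Anosov automorphisms and skew products}, Adv. Math. 355 (2019).
\bibitem[Wa]{Wa} P. Walters, \emph{Conjugacy properties of affine transformations of nilmanifolds}, Math. Systems Theory 4 (1970).
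\bibitem[W]{W} Z. J. Wang, \emph{Global periodic-data rigidity for irreducible toral automorphisms}, arXiv:2606.29603.
\bibitem[Y]{Y} H. Yamabe, \emph{On an arcwise connected subgroup of a Lie group}, Osaka Math. J. 2 (1950).
\end{thebibliography}

\end{document}
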